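\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem*{hypstar}{Hypothesis \ref{GEH}*}
\newtheorem*{thmstar}{Theorem \ref{main}*}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\rad}{rad}

\title[Varying the first term]{Varying the first term: Diophantine consequences of the generalized Elliott--Halberstam conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

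\begin{document}

\begin{abstract}
The generalized Elliott--Halberstam conjecture (GEH) predicts that Dirichlet convolutions are evenly distributed in the progressions $a \bmod q$, on average over $q\leq x^{1-\epsilon}$, however $a$ is chosen in terms of $q$. We prove that GEH implies Bourgain's arithmetic Kakeya conjecture, and that the latter bounds the number of integer points of a variety by the number of lattice points on its tangent spaces. It follows that GEH implies the $abc$ conjecture with $O(X^{\epsilon})$ exceptions up to $X$, the expected density of squarefree values of polynomials of every degree with a square-root error term, and Zhao's conjecture on the large sieve with power moduli. Unconditionally, we construct a multiplicative sequence of density $1-o(1)$ which is well distributed for each fixed $a$, but has a deficient reduced class to every modulus near $x^{1-1/(10\log\log x)}$.
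\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Much of what is known about primes in arithmetic progressions depends very little on their being prime. Motohashi \cite{Mo} extended the Bombieri--Vinogradov theorem to general Dirichlet convolutions, and Granville and Soundararajan \cite{GSo} found Maier's irregularities in every sequence with enough arithmetic structure. In the same spirit, Fiorilli \cite{Fi} showed for a wide class of sequences that a fixed integer $a$ leaves a trace on the progressions $a \bmod q$, on average over $q\leq x/M$. The trace is faint: a typical progression has about $M$ terms, and the bias amounts to at most a power of $\log M$ of them. Once $M\geq x^{\epsilon}$, the first term is expected to have little influence for most moduli, even if it is chosen separately for each of them. For convolutions, this is the generalized Elliott--Halberstam conjecture of \cite{Po}, whose version for fixed $a$ goes back to \cite{BFI}. It implies that $p_{n+1}-p_n\leq 6$ infinitely often \cite{Po}, and Tao \cite{Ta} showed that it gives cancellation in short character sums.

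We will show that this conjecture also contains a good part of Diophantine analysis. It implies that the $abc$ conjecture has at most $X^{o(1)}$ exceptions up to $X$, and it settles the problem of squarefree values of polynomials. Although it is a statement about averages, it gives the equidistribution of squarefree numbers to \emph{every} modulus $q\leq x^{1-\epsilon}$, and in \emph{every} interval $[x,x+x^{\epsilon}]$.

There are two steps. Suppose that first terms $a_q$ can be chosen so that the progressions $a_q \bmod q$ overlap heavily, filling only $x^{1-\epsilon}$ integers up to $x$. A convolution has enough free coefficients to be large on all of these integers while having a tiny mean value, so the conjecture fails. Next, a Diophantine equation with many more solutions than its linearization produces such a choice of first terms. The first step can also be applied to the overlapping families which are known to exist, and this gives an unconditional irregularity much larger than those of Maier's type.

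Apart from this last result, our theorems are implications between open conjectures. We prove no new case of the generalized conjecture. We also make essential use of its arbitrary coefficients, so nothing is claimed about the Elliott--Halberstam conjecture for the primes alone.

Section \ref{examples} contains the concrete statements, together with earlier work on each problem. The hypotheses are laid out in Section \ref{definitions}. The general theorems are stated in Section \ref{results} and proved in Section \ref{proofs}, and the examples are deduced in Section \ref{further}.

\subsection{Acknowledgements}
Several ideas are borrowed. The deduction of a Kakeya estimate from a conjecture of multiplicative number theory was initiated by Bourgain \cite{Bo1,Bo2}, who started from Montgomery's conjectures on Dirichlet polynomials. Lemma \ref{lines} is a variant of \cite[Proposition 2.1]{GR}, and the set used for Theorem \ref{irregular} is that of Green and Ruzsa \cite[Section 5]{GR}. Altering a multiplicative function at large primes in order to spoil its distribution is an idea used by Granville and Shao \cite{GSh}. Lemma \ref{curves} uses the companion linearization of a polynomial; for Kakeya estimates along curves over finite fields, see \cite{EOT}. The proof of Theorem \ref{tangent} imitates deformation to the normal cone \cite[Chapter 5]{Fu}. The tangent vectors in the proof of Theorem \ref{abc} are essentially the arithmetic derivatives of Pasten \cite{Pas}, and the computation made with them is the Wronskian proof of the Mason--Stothers theorem.

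\section{Examples}
\label{examples}

In this section, GEH means that Hypothesis \ref{GEH} below holds for every $\theta<1$. It can be replaced everywhere by Hypothesis \ref{GEH}* for every $\theta<1$, or by Bourgain's conjecture (Hypothesis \ref{K} for every $\eta>0$). Throughout the paper $\epsilon>0$ is fixed and arbitrarily small, and implied constants may depend on any quantity which is declared to be fixed.

\subsection{Exceptions to the $abc$ conjecture}
An \emph{$abc$ triple} consists of coprime positive integers with $a+b=c$. We write $\rad(n)$ for the product of the primes dividing $n$.

\begin{theorem}
\label{abc}
Assume GEH. For $X\geq 2$ and $Y\geq 1$, the number of $abc$ triples with $c\leq X$ and $\rad(abc)\leq Yc$ is $O(YX^{\epsilon})$. In particular, only $O(X^{\epsilon})$ triples with $c\leq X$ satisfy $\rad(abc)\leq c$.
\end{theorem}

Unconditionally, the number of triples with $\rad(abc)\leq c^{1-\epsilon}$ is only known to be at most a fixed power of $X$. The classical exponent is $2/3$; it was lowered to $33/50$ by Browning, Lichtman and Ter\"av\"ainen \cite{BLT}, and somewhat further since. Taking $Y=X^{\lambda-1}$ with $\lambda\geq 1$, we get the bound $X^{\lambda-1+\epsilon}$ for the number of triples with $\rad(abc)\leq c^{\lambda}$. This is the exponent in a question of Mazur \cite{Ma}, which Kane \cite{Ka} confirmed for $\lambda\geq 2$.

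\begin{rem}
Applying the theorem to $(1,n,n+1)$ shows that there are $O(X^{\epsilon})$ pairs of consecutive powerful numbers up to $X$. Applying it to $(1,Du^2,t^2)$ shows that for fixed $C$, only $O(X^{1/2+\epsilon})$ integers $D\leq X$ admit a solution of $t^2-Du^2=1$ with $1<t\leq X^C$.
\end{rem}

\subsection{Squarefree values of polynomials}
For $g\in\Z[t]$, let $\rho_g(m)$ be the number of roots of $g$ modulo $m$. We put $\mu(0):=0$ and $\mu(-n):=\mu(n)$.

\begin{theorem}
\label{squarefree}
Assume GEH and fix $k\geq 1$. Let $H\geq 2$, and let $g\in\Z[t]$ be a polynomial of degree $k$ without repeated roots, whose coefficients are at most $H$ in absolute value. For every positive integer $N\leq H$,
$$ \sum_{n\leq N}\mu^2(g(n)) = N\prod_p\left(1-\frac{\rho_g(p^2)}{p^2}\right)+O\big(N^{1/2}H^{\epsilon}\big).$$
\end{theorem}

For a fixed irreducible $g$, the asymptotic formula is due to Hooley \cite{Ho1} in degree $3$, and a proof in degree $4$ is given in the recent preprint \cite{OA1}. Granville \cite{Gr} obtained it in all degrees from the $abc$ conjecture, without a power saving.

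\begin{rem}
Because of the uniformity in $g$, the linear case is already of interest. It gives, for all $q\leq x$, $(a,q)=1$ and $1\leq N\leq x$,
\begin{align*}
\sum_{\substack{n\leq x\\ n\equiv a \bmod q}}\mu^2(n)&=\frac xq\prod_{p\nmid q}\left(1-\frac1{p^2}\right)+O\left(\Big(\frac xq\Big)^{1/2}x^{\epsilon}\right),\\
\sum_{x<n\leq x+N}\mu^2(n)&=\frac{6N}{\pi^2}+O\big(N^{1/2}x^{\epsilon}\big).
\end{align*}
Hooley's unconditional version of the first formula \cite{Ho2} has the additional error term $q^{1/2+\epsilon}$, which restricts it to $q\leq x^{2/3-\epsilon}$. In the second, Pandey \cite{Pan} obtains an asymptotic for $N\geq x^{\sigma}$ with $\sigma$ slightly less than $1/5$.
\end{rem}

\subsection{The large sieve with power moduli}
We write $e(t):=e^{2\pi i t}$.

\begin{theorem}
\label{sieve}
Assume GEH and fix $k\geq 2$. For $Q,N\geq 1$ and any complex numbers $c_n$,
$$\sum_{q\leq Q}\ \sum_{\substack{1\leq a\leq q^k\\ (a,q)=1}}\Bigg|\sum_{n\leq N}c_n\, e\Big(\frac{an}{q^k}\Big)\Bigg|^2\ll Q^{\epsilon}\big(N+Q^{k+1}\big)\sum_{n\leq N}|c_n|^2.$$
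\end{theorem}

This is a conjecture of Zhao \cite{Zh}, which is open even for $k=2$. See \cite{BZ,BCLZ} for unconditional bounds, and \cite{Ba} for partial progress under Hooley's Hypothesis $R^*$.

\subsection{Integers free of a thin set of primes}
Our last example is unconditional.

\begin{definition}
\label{sifted}
Given a set $\B$ of primes, let $\A(x)$ be the number of positive integers $n\leq x$ with no prime factor in $\B$, and let $\A(x;q,a)$ be the number of these with $n\equiv a \bmod q$.
\end{definition}

\begin{theorem}
\label{irregular}
Let $x$ be a large integer and put $\delta:=1/(10\log\log x)$. There is a set $\B$ of primes with $\sum_{p\in\B}1/p\leq x^{-\delta}$ for which the following hold.
\begin{enumerate}
\item[(i)] We have
$$\sum_{q\leq \sqrt x}\max_a\left|\A(x;q,a)-\frac{\A(x)}q\right|\ll x^{1-\delta/3}.$$
\item[(ii)] Uniformly for $|a|\leq x$,
$$\sum_{q\leq x^{1-\delta/2}}\left|\A(x;q,a)-\frac{\A(x)}q\right|\ll x^{1-\delta/3}.$$
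\item[(iii)] For every $q$ with $x^{1-\delta}\leq q\leq x^{1-\delta/2}$, there is an $a$ coprime to $q$ such that
$$\A(x;q,a)\leq\left(1-\frac{\delta}{25}\right)\frac{\A(x)}q.$$
\end{enumerate}
\end{theorem}

\begin{rem}
The relative deviation in (iii) is of order $1/\log\log x$. Maier's matrix method, as used in \cite{FGHM,GSo}, produces relative deviations of size roughly $u^{-u}$ with $u=\log(x/q)/\log\log x$. In our range this is smaller than any power of $1/\log x$. The multiplicative functions constructed by Granville and Shao \cite{GSh} have relative deviation of order $1/\log x$.
\end{rem}

\section{Definitions and Hypotheses}
\label{definitions}

\subsection{Sequences and sets}
For a finitely supported sequence $\gamma$ and $(a,q)=1$, put
$$\Delta(\gamma;q,a):=\sum_{n\equiv a \bmod q}\gamma(n)-\frac1{\phi(q)}\sum_{(n,q)=1}\gamma(n).$$
Sequences are understood to vanish at $n\leq 0$. We denote Dirichlet convolution by $*$ and the divisor function by $\tau$.

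\begin{definition}
For $E\subset\Z$ and positive integers $q$ and $M$, let
$$E^*(q;M):=\max_{a\in\Z}\#\{1\leq r\leq M: a+qr\in E\}.$$
Let $F_M(Q)$ be the least size of a set $E$ with $E^*(q;M)=M$ for every $q\leq Q$.
\end{definition}

Thus $F_M(Q)$ measures how much $Q$ progressions of length $M$, with differences $1,\dots,Q$, can be made to overlap by a choice of their first terms. Trivially $F_M(Q)\leq QM$.

\subsection{Hypotheses}
The first two hypotheses depend on a fixed level $0<\theta<1$. The following is the generalized Elliott--Halberstam conjecture of \cite[Section 2]{Po}. For $\theta<1/2$ it is Motohashi's theorem.

\begin{hypothesis}
\label{GEH}
Fix $\epsilon>0$ and $A\geq 1$. Let $x^{\epsilon}\leq L,N\leq x^{1-\epsilon}$ with $LN\asymp x$. Let $\alpha$ and $\beta$ be real sequences, which may depend on $x$, supported on $[L,2L]$ and $[N,2N]$ respectively, and bounded by $(\tau(n)\log x)^{O(1)}$. Suppose that
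\begin{equation}
\label{SW}
\Delta(\beta\one_{(\cdot,r)=1};q,a)\ll\tau(qr)^{O(1)}N(\log x)^{-B}
\end{equation}
for every fixed $B$, all $q,r\geq 1$ and all $a$ coprime to $q$. Then
$$\sum_{q\leq x^{\theta}}\max_{(a,q)=1}|\Delta(\alpha*\beta;q,a)|\ll\frac x{(\log x)^A}.$$
\end{hypothesis}

We can work instead with a hypothesis on the sequences of Definition \ref{sifted}. It concerns only completely multiplicative functions which equal $1$ at almost every integer, and it asks for no rate of decay.

\begin{hypstar}
Fix $\epsilon>0$. As $x\to\infty$, uniformly over the sets $\B$ of primes with $\sum_{p\in\B}1/p\leq x^{-\epsilon}$,
$$\sum_{q\leq x^{\theta}}\max_{(a,q)=1}\left|\A(x;q,a)-\frac{\A(x)}q\right|=o(x).$$
\end{hypstar}

The last hypothesis depends on a fixed number $\eta>0$.

\begin{hypothesis}
\label{K}
For every fixed $\epsilon>0$ we have $F_{\lceil Q^{\eta}\rceil}(Q)\gg Q^{1-\epsilon}$.
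\end{hypothesis}

We refer to the assertion that this holds for all $\eta>0$ as \emph{Bourgain's conjecture}; see \cite{Bo1,Bo2} and \cite[(1.1)]{GR}. It follows at once from the arithmetic Kakeya conjecture of Katz and Tao, in the form \cite[Conjecture 1]{GR}, and it implies the Kakeya conjecture in $\mathbb R^n$ for every $n$. The Euclidean problem has been solved for $n=3$ by Wang and Zahl \cite{WZ}, and solutions in higher dimensions were announced in 2026 (see for instance \cite{OA2}). To our knowledge the arithmetic conjecture remains open. The inequalities of Katz and Tao \cite{KT} give it with the exponent $0.59$ in place of $1-\epsilon$.

\subsection{The tangent count}
Let $f=(f_1,\dots,f_s)$ be a tuple of polynomials in $\Z[z_1,\dots,z_n]$, with Jacobian matrix $Df$, and let $B_1,\dots,B_n$ be positive integers.

\begin{definition}
We put
$$\mathcal Z:=\{z\in\Z^n: f(z)=0,\ |z_i|\leq B_i \text{ for all } i\},$$
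and for $z\in\mathcal Z$,
$$T(z):=\#\{w\in\Z^n: Df(z)w=0,\ |w_i|\leq 2B_i\text{ for all } i\}.$$
\end{definition}

The $w$ counted by $T(z)$ will be called \emph{tangent vectors} at $z$, and the $B_i$ the \emph{sides} of the box. Note that $T(z)\geq 1$.

\section{Main result}
\label{results}

The main result has two halves. The first says that under Hypothesis \ref{GEH}, no choice of first terms can concentrate many progressions on a thin set.

\begin{theorem}
\label{main}
Assume Hypothesis \ref{GEH} at level $\theta$, and fix $0<\epsilon<1$ and $A\geq 1$. Let $Q$ and $M$ be positive integers such that $x:=QM\geq 2$ and $Q\leq x^{\theta}$. Every set $E\subset \Z$ with $|E|\leq x^{1-\epsilon}$ satisfies
\begin{equation}
\label{thin}
\sum_{q\leq Q}E^*(q;M)\ll\frac x{(\log x)^A}.
\end{equation}
In particular $F_M(Q)\gg(QM)^{1-\epsilon}$, and Hypothesis \ref{K} holds for all $\eta\geq(1-\theta)/\theta$.
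\end{theorem}

\begin{thmstar}
Hypothesis \ref{GEH}* at level $\theta$ implies Hypothesis \ref{K} for all $\eta>(1-\theta)/\theta$.
\end{thmstar}

The second half reduces upper bounds for polynomial equations to upper bounds for linear ones.

\begin{theorem}
\label{tangent}
Fix $n,s,k\geq 1$ and $0<\eta\leq 1$, and assume Hypothesis \ref{K} for this $\eta$. Let $H\geq 2$. Suppose that $f_1,\dots,f_s\in\Z[z_1,\dots,z_n]$ have degree at most $k$, and that their coefficients and the sides $B_i$ are at most $H$ in absolute value. Then
$$\sum_{z\in\mathcal Z}\frac1{T(z)}\ll H^{C\eta},$$
where $C$ depends only on $n$, $s$ and $k$.
\end{theorem}

\begin{remark}
Together, these theorems show that Hypothesis \ref{GEH} at a level $\theta\geq 1/2$ gives the bound $H^{2C(1-\theta)}$. For a given $\epsilon$ and a given degree, each of Theorems \ref{abc}, \ref{squarefree} and \ref{sieve} therefore needs only a single level $\theta<1$.
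\end{remark}

\begin{remark}
Very little of Hypothesis \ref{GEH} is used: $\alpha$ will be the indicator function of a set, and $\beta$ that of an interval. On the other hand, uniformity in $a$ is essential. For fixed $a$, an integer $n\neq a$ lies in only $\tau(|n-a|)$ of the classes $a \bmod q$, so thin sets are harmless in the setting of \cite{BFI} and \cite{Fi}.
\end{remark}

\begin{remark}
Theorem \ref{tangent} is an arithmetic form of the fact that the dimension of a variety is at most that of its tangent spaces. Over $\mathbb F_q[t]$, the solutions of bounded degree are the $\mathbb F_q$-points of a variety, and can be counted with B\'ezout's theorem. This is how the analogue of Zhao's conjecture is approached in \cite{BBCL}. Over $\Z$ there is no such variety, and Hypothesis \ref{K} takes its place.
\end{remark}

\section{Proof of the main result}
\label{proofs}

\subsection{From a set to an arithmetic sequence}
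The two propositions of this subsection are unconditional. The first turns a thin set into a convolution.

\begin{proposition}
\label{convolution}
Fix $0<\epsilon<1$. Let $Q$ and $M$ be positive integers with $x:=QM$ large enough, and let $E\subset\Z$ satisfy $|E|\leq x^{1-\epsilon}$. Put $N:=x^{\epsilon/2}$, $L:=x/N$ and $\beta:=\one_{(N,2N]}$. There is a set of integers in $(L,2L]$ whose indicator function $\alpha$ satisfies
$$\sum_{q\leq Q}\left(\frac{\phi(q)}q\right)^2E^*(q;M)\leq 18\sum_{q\leq Q}\max_{(a,q)=1}|\Delta(\alpha*\beta;q,a)|+x^{1-\epsilon/3}.$$
\end{proposition}

\begin{proof}
Denote the left hand side by $S$. For each $q\leq Q$, choose $a_q\in\Z$ and a set $R_q\subset\{1,\dots,M\}$ of size $E^*(q;M)$ such that $a_q+qr\in E$ for all $r\in R_q$. Now replace $a_q$ by its least non-negative residue modulo $x$. The numbers $a_q+qr$ with $r\in R_q$ then lie in
$$E':=(E+x\Z)\cap[1,2x],$$
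and $|E'|\leq 2|E|$.

The sequence $\gamma:=\one_{(L,2L]}*\beta$ is supported on $(x,4x]$. For each integer $t$ with $|t|\leq 4x$, let $\alpha_t$ be the indicator function of those $m\in(L,2L]$ which divide some element of $(E'+t)\cap(x,4x]$. By construction,
\begin{equation}
\label{agree}
(\alpha_t*\beta)(n)=\gamma(n)\qquad\text{for all } n\in E'+t,
\end{equation}
whereas the divisor bound gives
\begin{equation}
\label{mass}
\sum_n(\alpha_t*\beta)(n)\leq 2N|E'|\max_{n\leq 4x}\tau(n)\leq x^{1-\epsilon/2+o(1)}.
\end{equation}

We choose $t$ by averaging. Let
$$J(t):=\sum_{\substack{q\leq Q\\ (a_q+t,q)=1}}\ \sum_{r\in R_q}\gamma(a_q+t+qr).$$
For given $q$ and $r$, the number $n=a_q+t+qr$ takes every value in $(x,4x]$ exactly once as $t$ varies, and $(n,q)=(a_q+t,q)$. Moreover, for $x$ large enough,
$$\sum_{(n,q)=1}\gamma(n)=\left(\frac{\phi(q)}qL+O(\tau(q))\right)\left(\frac{\phi(q)}qN+O(\tau(q))\right)\geq\frac x2\left(\frac{\phi(q)}q\right)^2.$$
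Hence $\sum_{|t|\leq 4x}J(t)\geq xS/2$. There are at most $9x$ values of $t$, so one of them has $J(t)\geq S/18$. Take $\alpha:=\alpha_t$. By \eqref{agree} and the non-negativity of $\alpha*\beta$,
\begin{align*}
J(t)&\leq\sum_{q\leq Q}\max_{(a,q)=1}\sum_{n\equiv a\bmod q}(\alpha*\beta)(n)\\
&\leq\sum_{q\leq Q}\max_{(a,q)=1}|\Delta(\alpha*\beta;q,a)|+\sum_{q\leq Q}\frac1{\phi(q)}\sum_n(\alpha*\beta)(n).
\end{align*}
By \eqref{mass}, the last term is at most $x^{1-\epsilon/2+o(1)}$, and the result follows.
\end{proof}

The second proposition turns a thin set into a thin set of primes.

\begin{proposition}
\label{primes}
Let $x$ be a large integer, let $(\log x)^{-1/2}\leq\delta\leq 1/2$, and let $\QQ\subset\{1,\dots,x\}$. Suppose that a finite set $E\subset\Z$ contains, for each $q\in\QQ$, a progression with difference $q$ and $\lceil x/q\rceil$ terms. Then there is a set $\B$ of primes with
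$$\sum_{p\in\B}\frac1p\leq\frac{|E|(\log x)^2}{x^{1-\delta}}$$
such that for every $q\in\QQ$, some $a$ coprime to $q$ satisfies
$$\A(x;q,a)\leq\left(1-\frac{\delta}{24}\right)\frac xq+1.$$
\end{proposition}

\begin{proof}
Call a prime \emph{large} if it exceeds $x^{1-\delta}$. A positive integer up to $x$ has at most one large prime factor. For $q\in\QQ$, let $\mathcal N_q$ be the set of positive $n\leq x$ which are coprime to $q$ and have a large prime factor. For each $m\leq x^{\delta/2}$, there are at least $x/(2m\log x)$ large primes $p\leq x/m$ not dividing $q$. Using the elementary inequality $\sum_{m\leq y,\,(m,q)=1}1/m\geq(\phi(q)/q)\log y$, we get
$$|\mathcal N_q|\geq\frac{\delta}4\frac{\phi(q)}qx.$$

Let $P_q\subset E$ be the given progression with difference $q$. Its diameter is less than $x$. We have
$$\sum_{t\in\Z}|(P_q+t)\cap\mathcal N_q|=|P_q||\mathcal N_q|\geq\frac{\delta}4\frac{\phi(q)}qx|P_q|.$$
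If $t$ contributes to this sum, then $P_q+t$ meets $[1,x]$ and lies in a reduced class modulo $q$. Such $t$ lie in an interval of fewer than $2x$ integers, and their number is at most $(2x/q+1)\phi(q)\leq 3x\phi(q)/q$. Say that $t$ is \emph{good for $q$} if
$$|(P_q+t)\cap\mathcal N_q|\geq\frac{\delta}{24}|P_q|.$$
The other values of $t$ contribute at most $\frac\delta8\frac{\phi(q)}qx|P_q|$, so at least $\frac{\delta}8\frac{\phi(q)}qx$ values are good. They are distinct modulo $2x$, and hence occupy a proportion $\gg(\log x)^{-2/3}$ of the classes modulo $2x$.

Choose $\lfloor(\log x)^2\rfloor$ classes modulo $2x$ independently and uniformly at random. For a given $q$, the probability that none of them contains a good $t$ is at most $\exp(-c(\log x)^{4/3})<1/x$, with $c>0$ absolute. Thus there is a union $\mathcal T$ of at most $(\log x)^2$ classes which contains a good $t$ for every $q\in\QQ$.

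Let $\B$ consist of the large primes dividing some element of $(E+\mathcal T)\cap[1,x]$. Then $|\B|\leq|E|(\log x)^2$, which gives the bound on $\sum_{p\in\B}1/p$. If $t\in\mathcal T$ is good for $q$, then the reduced class containing $P_q+t$ has at least $\delta x/(24q)$ elements in $[1,x]$ with a prime factor in $\B$. It has at most $x/q+1$ elements in $[1,x]$ altogether.
\end{proof}

\subsection{Proofs of theorems \ref{main} and \ref{main}*}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $x$ is large. Let $\alpha$ and $\beta$ be as in Proposition \ref{convolution}. For $(a,q)=1$, M\"obius inversion gives
$$\sum_{\substack{n\equiv a\bmod q\\ (n,r)=1}}\beta(n)=\frac Nq\prod_{\substack{p\mid r\\ p\nmid q}}\left(1-\frac1p\right)+O(\tau(r)).$$
The main term does not depend on $a$, so the left hand side of \eqref{SW} is $O(\tau(r))$. Hypothesis \ref{GEH} therefore applies, with $\epsilon/2$ and $A+1$ in place of $\epsilon$ and $A$. Since $\phi(q)/q\gg1/\log\log x$, Proposition \ref{convolution} yields \eqref{thin}.

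If $E^*(q;M)=M$ for all $q\leq Q$, then the sum in \eqref{thin} equals $x$. Hence $F_M(Q)>x^{1-\epsilon}$ for large $x$. Finally, if $\eta\geq(1-\theta)/\theta$ and $M=\lceil Q^{\eta}\rceil$, then $Q\leq(QM)^{\theta}$, which gives Hypothesis \ref{K}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}*]
Let $Q$ be a large integer, $M:=\lceil Q^{\eta}\rceil$ and $x:=\lfloor QM/2\rfloor$, so that $Q\leq x^{\theta}$. It is enough to show that $F_M(Q)>Q$. Suppose instead that some set $E$ with $|E|\leq Q$ contains an $M$-term progression with each difference $q\leq Q$.

For $Q/2<q\leq Q$ we have $\lceil x/q\rceil\leq M$. We apply Proposition \ref{primes} to these moduli, with $\delta:=(1-\theta)/3$. The resulting set $\B$ satisfies $\sum_{p\in\B}1/p\leq x^{-2\delta}(\log x)^2\leq x^{-\delta}$, so $\A(x)\geq x-x^{1-\delta}$. For each of our moduli there is thus a reduced class $a$ with
$$\frac{\A(x)}q-\A(x;q,a)\geq\frac{\delta x}{24q}-\frac{x^{1-\delta}}q-1\gg\frac xq.$$
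Summing over $Q/2<q\leq Q$ contradicts Hypothesis \ref{GEH}*.
\end{proof}

\subsection{Lines and curves}
In this subsection and the next, we assume Hypothesis \ref{K} for a fixed $0<\eta\leq 1$. We first extend it to arbitrary sets of directions in $\Z^D$.

\begin{lemma}
\label{lines}
Let $D$ and $H$ be positive integers, and put $Q:=(2H+1)^D$ and $M:=\lceil Q^{\eta}\rceil$. Let $V\subset\Z^D\cap[-H,H]^D$. Suppose that a finite set $G\subset\Z^D$ contains a progression $\{b_v+rv:1\leq r\leq M\}$ for every $v\in V$. Then $|V|\ll M^2|G|$.
\end{lemma}

\begin{proof}
We may assume that $V$ is non-empty. The homomorphism $\pi:\Z^D\to\Z$ given by $\pi(v):=\sum_iv_i(2H+1)^{i-1}$ is injective on $V$, and $|\pi(v)|<Q/2$ there. If $1\leq q\leq Q$ and $t$ is a uniformly random integer in $(-Q,2Q]$, then $q\in\pi(V)+t$ with probability $|V|/(3Q)$. With $\lceil 3Q\log(2Q)/|V|\rceil$ independent choices of $t$, each $q$ is missed with probability at most $1/(2Q)$. Hence there is a set $\mathcal T$ with
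$$|\mathcal T|\ll \frac{Q\log Q}{|V|}\qquad\text{and}\qquad\{1,\dots,Q\}\subset\pi(V)+\mathcal T.$$
The set
$$E:=\{\pi(g)+rt: g\in G,\ t\in\mathcal T,\ 1\leq r\leq M\}$$
contains $\pi(b_v)+r(\pi(v)+t)$ for all $v\in V$, $t\in\mathcal T$ and $1\leq r\leq M$. By Hypothesis \ref{K},
$$Q^{1-\eta/2}\ll F_M(Q)\leq|E|\ll M|G|\frac{Q\log Q}{|V|}.$$
The lemma follows since $Q^{\eta/2}\log Q\ll M$.
\end{proof}

We now replace lines by polynomial curves. The direction of a curve is its top coefficient.

\begin{lemma}
\label{curves}
Fix $d,k\geq 1$. Let $H$ be a positive integer and put $M:=\lceil(2H+1)^{dk\eta}\rceil$. Let $\mathcal P$ be a set of polynomials
$$P(r)=c_0+c_1r+\dots+c_kr^k,\qquad c_j\in\Z^d\cap[-H,H]^d,$$
and let $\mathcal C$ be the set of their coefficients $c_k$. Then
$$|\mathcal C|\ll M^{dk+2}\max_{1\leq r\leq M}\#\{P(r):P\in\mathcal P\}.$$
\end{lemma}

\begin{proof}
Denote the maximum by $K$. For $P\in\mathcal P$ and arbitrary $u_1,\dots,u_{k-1}\in\Z^d\cap[-H,H]^d$, put $u_0:=0$, $u_k:=c_k$ and
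$$\ell_j(r):=c_j-u_j+ru_{j+1}\qquad(0\leq j\leq k-1).$$
Then $\ell(r):=(\ell_0(r),\dots,\ell_{k-1}(r))$ is a line in $\Z^{dk}$ with direction $(u_1,\dots,u_{k-1},c_k)$. The set $V$ of these directions has size $(2H+1)^{d(k-1)}|\mathcal C|$. Let $G$ be the set of all the points $\ell(r)$ with $1\leq r\leq M$.

The auxiliary vectors cancel in the telescoping sum
$$\sum_{j=0}^{k-1}r^j\ell_j(r)=P(r).$$
Hence $\ell(r)$ is determined by $r$, $P(r)$ and $\ell_1(r),\dots,\ell_{k-1}(r)$. Each coordinate of $\ell_j(r)$ is at most $(M+2)H$ in absolute value, so
$$|G|\leq MK\big((M+2)(2H+1)\big)^{d(k-1)}.$$
We apply Lemma \ref{lines} with $D=dk$ and cancel the factor $(2H+1)^{d(k-1)}$. This gives $|\mathcal C|\ll M^{d(k-1)+3}K\leq M^{dk+2}K$.
\end{proof}

\subsection{Proof of Theorem \ref{tangent}}

\begin{proof}[Proof of Theorem \ref{tangent}]
Let $U$ be the set of $u\in\Z^n$ with $|u_i|\leq B_i$ for all $i$. To each $z\in\mathcal Z$ and $u\in U$ we attach the curve
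$$P_{z,u}(r):=\left(r^{k-1}(rz+u),\ r^{k+1}f\Big(z+\frac ur\Big)\right)$$
in dimension $d:=n+s$. Since $f(z)=0$, Taylor's formula gives $f(z+w)=\sum_{j=1}^k\Phi_j(z,w)$. Here $\Phi_j$ has integer coefficients and is homogeneous of degree $j$ in $w$, and $\Phi_1(z,w)=Df(z)w$. The second component of $P_{z,u}(r)$ is thus $\sum_{j=1}^k\Phi_j(z,u)r^{k+1-j}$. It follows that $P_{z,u}$ is a polynomial in $r$ of degree at most $k$, with integer coefficients of size $O(H^{k+1})$, and that its coefficient of $r^k$ is
$$\big(z,\ Df(z)u\big).$$

Let $\mathcal C$ be the set of these top coefficients. If $u,u'\in U$ and $Df(z)u=Df(z)u'$, then $u-u'$ is a tangent vector at $z$. For given $z$, the vector $Df(z)u$ therefore takes at least $|U|/T(z)$ values, and so
\begin{equation}
\label{many}
|\mathcal C|\geq|U|\sum_{z\in\mathcal Z}\frac1{T(z)}.
\end{equation}

On the other hand, let $r\geq 1$ be an integer and put $v:=rz+u$. Then
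$$P_{z,u}(r)=\big(r^{k-1}v,\ r^{k+1}f(v/r)\big)$$
depends on $z$ and $u$ only through $v$. As $|v_i|\leq(r+1)B_i$, we get
\begin{equation}
\label{few}
\#\{P_{z,u}(r):z\in\mathcal Z,\ u\in U\}\leq(r+1)^n|U|.
\end{equation}

We apply Lemma \ref{curves} with an integer of size $O(H^{k+1})$ in place of $H$, so that $M\ll H^{dk(k+1)\eta}$. Inserting \eqref{many} and \eqref{few} and dividing by $|U|$, we obtain
$$\sum_{z\in\mathcal Z}\frac1{T(z)}\ll M^{dk+n+2}.$$
This is the theorem, with $C=dk(k+1)(dk+n+2)$.
\end{proof}

\section{Further Proofs}
\label{further}

We now return to the examples. Any of the assumptions allowed in Section \ref{examples} gives Hypothesis \ref{K} for all $\eta>0$, by Theorems \ref{main} and \ref{main}*. In the notation of Theorem \ref{tangent}, every non-empty subset $\mathcal Z'\subset\mathcal Z$ then satisfies
\begin{equation}
\label{principle}
|\mathcal Z'|\ll H^{\epsilon}\max_{z\in\mathcal Z'}T(z).
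\end{equation}
This is the only conditional input in what follows.

To use \eqref{principle}, we describe the factorization of an integer by boundedly many variables. Fix $j\geq1$. Every integer $m\neq0$ can be written as
\begin{equation}
\label{factor}
m=m_0x_1x_2^2\cdots x_j^j,\qquad x_i:=\prod_{p^i\parallel m}p,
\end{equation}
where each prime factor of $m_0$ has exponent greater than $j$. Let $X_i$ be the power of $2$ with $x_i\leq X_i<2x_i$. We call $(m_0,X_1,\dots,X_j)$ the \emph{shape} of $m$. Regard the right hand side of \eqref{factor} as a monomial in $x_1,\dots,x_j$. Its derivative in the direction $w\in\Z^j$ is $m\xi_m(w)$, where
$$\xi_m(w):=\sum_{i=1}^j\frac{iw_i}{x_i}.$$

\begin{lemma}
\label{shapes}
For $X\geq 2$, the integers with $0<|m|\leq X$ have $O(X^{1/j})$ shapes. Moreover, for any $m\neq0$, the following hold as $w$ ranges over the integer vectors with $|w_i|\leq2X_i$.
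\begin{enumerate}
\item[(i)] We have $\xi_m(w)\ll1$ and $\rad(m)\xi_m(w)\in\Z$.
\item[(ii)] Each value of $\xi_m(w)$ modulo $1$ is taken by $O(1)$ vectors $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number of $(j+1)$-full integers up to $X$ is $O(X^{1/(j+1)})$, and there are $O((\log X)^j)$ choices for the $X_i$. This gives the first claim. Part (i) is clear, since $|w_i|<4x_i$ and $x_i\mid\rad(m)$. For (ii), suppose that $\xi_m(w)-\xi_m(w')\in\Z$. The $x_i$ are pairwise coprime, so $x_i\mid i(w_i-w_i')$ for each $i$. As $|w_i-w_i'|<8x_i$, there are $O(1)$ choices for $w'$ given $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abc}]
By a dyadic decomposition we may assume that $X/2<c\leq X$. Fix $j\geq3/\epsilon$. By Lemma \ref{shapes}, there are $O(X^{\epsilon})$ choices for the shapes of $a$, $b$ and $c$. The triples with given shapes correspond to distinct zeros of
$$f:=a_0\prod_{i=1}^jx_i^i+b_0\prod_{i=1}^jy_i^i-c_0\prod_{i=1}^jz_i^i$$
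in the box whose sides are the powers of $2$ occurring in the shapes. We can take $H=2X$. By \eqref{principle}, it is enough to show that such a zero has $O(Y)$ tangent vectors.

Let $(u,v,w)\in\Z^{3j}$ be a tangent vector, and abbreviate $\xi_a:=\xi_a(u)$, $\xi_b:=\xi_b(v)$ and $\xi_c:=\xi_c(w)$. The tangent equation is $a\xi_a+b\xi_b=c\xi_c$. Since $c=a+b$, it shows that the three numbers
$$\omega:=\frac{\xi_c-\xi_b}a=\frac{\xi_a-\xi_c}b=\frac{\xi_a-\xi_b}c$$
are indeed equal. Put $R:=\rad(abc)=\rad(a)\rad(b)\rad(c)$. By Lemma \ref{shapes}(i),
$$\frac a{\rad(a)}R\omega=\rad(b)\rad(c)(\xi_c-\xi_b)\quad\text{and}\quad\frac b{\rad(b)}R\omega=\rad(a)\rad(c)(\xi_a-\xi_c)$$
are integers. As $(a,b)=1$, it follows that $R\omega\in\Z$. The third expression for $\omega$ gives $R\omega\ll R/c\leq Y$. Hence $\omega$ takes $O(Y)$ values.

The value of $\omega$ determines $\xi_a-\xi_b$ and $\xi_a-\xi_c$. The denominators of $\xi_a$, $\xi_b$ and $\xi_c$ divide the pairwise coprime integers $\rad(a)$, $\rad(b)$ and $\rad(c)$, so each of the three is then determined modulo $1$. By Lemma \ref{shapes}(ii), this leaves $O(1)$ choices for $(u,v,w)$.
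\end{proof}

\begin{proof}[Proof of Theorem \ref{squarefree}]
Let $R$ be the absolute value of the resultant of $g$ and $g'$. Then $0<R\ll H^{2k-1}$, and every common divisor of $g(n)$ and $g'(n)$ divides $R$. Let $\mathcal E$ be the set of $n\leq N$ such that $g(n)\neq0$ and $d^2\mid g(n)$ for some squarefree $d>N^{1/2}$ coprime to $R$. We claim that
\begin{equation}
\label{exceptional}
|\mathcal E|\ll N^{1/2}H^{\epsilon}.
\end{equation}

Since $g(n)\ll H^{k+1}$, we can fix $j$ so large that $g(n)$ has $O(H^{\epsilon/2})$ possible shapes. The $n\in\mathcal E$ for which $g(n)$ has the shape $(m_0,X_1,\dots,X_j)$ give distinct zeros of
$$f(t,x_1,\dots,x_j):=g(t)-m_0x_1x_2^2\cdots x_j^j$$
in the box with sides $N,X_1,\dots,X_j$. The coefficients and the sides are all $O(H^{k+1})$. A tangent vector $(h,w)$ at such a zero satisfies
$$g'(n)h=g(n)\xi_{g(n)}(w).$$
By Lemma \ref{shapes}(i), the right hand side is an integer multiple of $g(n)/\rad(g(n))$, and hence of $d$. But $d$ divides $g(n)$ and is coprime to $R$, so it is coprime to $g'(n)$. Thus $d\mid h$. As $|h|\leq2N$, there are $O(N^{1/2})$ choices for $h$. Each of them determines $\xi_{g(n)}(w)$, and so leaves $O(1)$ choices for $w$. The claim now follows from \eqref{principle}.

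The rest of the proof is the usual sieve, carried out uniformly in $g$. For $m\in\Z$, put
$$\nu(m):=\sum_{e\mid R}\ \sum_{\substack{d\leq N^{1/2}\\ (d,R)=1}}\mu(e)\mu(d)\one_{e^2d^2\mid m}.$$
This is a truncation of the identity $\mu^2(m)=\sum_{l^2\mid m}\mu(l)$, valid for $m\neq 0$. If $g(n)\neq0$ and $n\notin\mathcal E$, then no term is lost, and $\nu(g(n))=\mu^2(g(n))$. If $n\in\mathcal E$, then $\nu(g(n))\ll H^{\epsilon}$ by the divisor bound. At the at most $k$ integer roots of $g$, we use $|\nu(0)|\leq\tau(R)N^{1/2}$. Therefore, by \eqref{exceptional},
\begin{equation}
\label{truncate}
\sum_{n\leq N}\mu^2(g(n))=\sum_{n\leq N}\nu(g(n))+O(N^{1/2}H^{2\epsilon}).
\end{equation}

For every prime $p$, the solutions of $p^2\mid g(n)$ form a disjoint union of at most $k$ residue classes, each with modulus $1$, $p$ or $p^2$. Indeed, if $g$ is non-zero in $\mathbb F_p[t]$, then it has at most $k$ roots there, and each of them has $0$, $1$ or $p$ lifts to a root modulo $p^2$. If $p$ exactly divides the content of $g$, we use the roots of $g/p$ modulo $p$. If $p^2$ divides the content, every $n$ is a solution. By the Chinese remainder theorem, we deduce for squarefree $l$ that
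$$\#\{n\leq N:l^2\mid g(n)\}=\frac{\rho_g(l^2)}{l^2}N+O(k^{\omega(l)}),$$
where $\omega(l)$ is the number of prime factors of $l$. Hence
$$\sum_{n\leq N}\nu(g(n))=N\prod_{p\mid R}\left(1-\frac{\rho_g(p^2)}{p^2}\right)\sum_{\substack{d\leq N^{1/2}\\ (d,R)=1}}\frac{\mu(d)\rho_g(d^2)}{d^2}+O(N^{1/2}H^{\epsilon}).$$
The product lies in $[0,1]$. For $p\nmid R$, the roots of $g$ modulo $p$ are simple, so $\rho_g(p^2)\leq k$. Completing the sum over $d$ therefore costs $O(N^{1/2+\epsilon})$. We substitute in \eqref{truncate} and rename $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sieve}]
The term $q=1$ is handled by the Cauchy--Schwarz inequality. By a dyadic decomposition, it is then enough to treat the moduli $Q/2<q\leq Q$, where $Q\geq2$ is a power of $2$. Put $L:=Q^{k+1}$. We claim that for each integer $1\leq b\leq L$, the interval $((b-1)/L,b/L]$ contains $O(Q^{\epsilon})$ of the fractions $a/q^k$.

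For a fraction in this interval, the integer $h:=bq^k-La$ satisfies $0\leq h<Q^k$. Thus $(a,q,h)$ is a zero of
$$f:=La-bq^k+h$$
in the box with sides $Q^k,Q,Q^k$, and we can take $H=L$. A tangent vector $(a',q',h')$ satisfies $La'-kbq^{k-1}q'+h'=0$. Multiplying by $q$ and using $bq^k=La+h$, we find that
$$L(qa'-kaq')=khq'-qh'.$$
The right hand side is at most $(2k+2)L$ in absolute value, so the integer $qa'-kaq'$ takes $O(1)$ values. Since $(a,q)=1$, each value determines $kq'$ modulo $q$. As $|q'|\leq2Q<4q$, this leaves $O(1)$ choices for $q'$, after which $a'$ and $h'$ are determined. The claim follows from \eqref{principle}.

Treating even and odd $b$ separately, we can split the fractions into $O(Q^{\epsilon})$ sets, each of which is $1/L$-spaced modulo $1$. By the classical large sieve inequality, each set contributes $\ll(N+L)\sum_n|c_n|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{irregular}]
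No hypothesis is used here. Let $W$ be the product of the odd primes up to $\frac12\log x$. By the prime number theorem, $W=x^{1/2+o(1)}$, and $W$ has $(5+o(1))\delta\log x$ prime factors. The proportion of squares among the classes modulo $W$ is therefore
$$\prod_{p\mid W}\frac{p+1}{2p}=x^{-(5\log2+o(1))\delta}.$$
Let $E$ be the set of integers $n\in[1,2x]$ such that $4n+r^2$ is a square modulo $W$ for some integer $0\leq r\leq x^{\delta}$. Since $5\log2>3.4$, we have $|E|\leq x^{1-2.4\delta}$ for large $x$.

For $x^{1-\delta}\leq q\leq x^{1-\delta/2}$, choose $a_q\in[1,W]$ with $a_q\equiv q^2\bmod W$. Then
$$4(a_q+qr)+r^2\equiv(2q+r)^2\bmod W,$$
so $E$ contains the $\lceil x/q\rceil$ numbers $a_q+qr$ with $0\leq r<x/q$. Let $\B$ be the set given by Proposition \ref{primes} for these moduli. It satisfies
$$\sum_{p\in\B}\frac1p\leq x^{-1.4\delta}(\log x)^2\leq x^{-\delta}.$$
The set $\mathcal S$ of positive integers up to $x$ with a prime factor in $\B$ thus has at most $x^{1-\delta}$ elements. Part (iii) follows from Proposition \ref{primes}, because $\A(x)\geq x-x^{1-\delta}$ and $q/x\leq x^{-\delta/2}=o(\delta)$.

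For the other two parts, let $\mathcal S(q,a)$ be the number of elements of $\mathcal S$ congruent to $a$ modulo $q$. We have
$$\left|\A(x;q,a)-\frac{\A(x)}q\right|\leq1+\frac{|\mathcal S|}q+\mathcal S(q,a),$$
and the first two terms on the right sum to $O(x^{1-\delta/2})$ over $q\leq x^{1-\delta/2}$. For any choice of classes $b_q$, the Cauchy--Schwarz inequality gives
$$\sum_{q\leq\sqrt x}\mathcal S(q,b_q)\leq|\mathcal S|^{1/2}\Bigg(\sum_{q,q'\leq\sqrt x}\frac{2x}{[q,q']}\Bigg)^{1/2}\ll x^{1-\delta/2}(\log x)^{3/2},$$
which proves (i). Similarly, for $|a|\leq x$,
$$\sum_{q\leq x^{1-\delta/2}}\mathcal S(q,a)\leq x^{1-\delta/2}+\sum_{\substack{n\in\mathcal S\\ n\neq a}}\tau(|n-a|)\ll x^{1-\delta/2}(\log x)^{3/2},$$
by the estimate $\sum_{n\leq2x}\tau(n)^2\ll x(\log x)^3$. This proves (ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBCL} N. Bag, S. Baier, S. Chakraborty and S. Lynch, \emph{The large sieve with polynomial moduli over $\mathbb F_q[t]$: a criterion for Zhao's conjecture}, arXiv:2612.04734.

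\bibitem{Ba} S. Baier, \emph{The large sieve for square moduli under Hypothesis $R^*$}, arXiv:2609.21195.

\bibitem{BCLZ} S. Baier, C. C. Corrigan, S. B. Lynch and L. Zhao, \emph{Lower and upper bounds for the large sieve with polynomial moduli}, arXiv:2611.38704.

\bibitem{BZ} S. Baier and L. Zhao, \emph{An improvement for the large sieve for square moduli}, J. Number Theory \textbf{128} (2008), 154--174.

\bibitem{BFI} E. Bombieri, J. B. Friedlander and H. Iwaniec, \emph{Primes in arithmetic progressions to large moduli}, Acta Math. \textbf{156} (1986), 203--251.

\bibitem{Bo1} J. Bourgain, \emph{Remarks on Montgomery's conjectures on Dirichlet sums}, in Geometric aspects of functional analysis, Lecture Notes in Math. \textbf{1469}, Springer, 1991, 153--165.

\bibitem{Bo2} J. Bourgain, \emph{On the distribution of Dirichlet sums}, J. Anal. Math. \textbf{60} (1993), 21--32.

\bibitem{BLT} T. Browning, J. D. Lichtman and J. Ter\"av\"ainen, \emph{Bounds on the exceptional set in the $abc$ conjecture}, arXiv:2410.12234v1.

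\bibitem{EOT} J. S. Ellenberg, R. Oberlin and T. Tao, \emph{The Kakeya set and maximal conjectures for algebraic varieties over finite fields}, Mathematika \textbf{56} (2010), 1--25.

\bibitem{Fi} D. Fiorilli, \emph{The influence of the first term of an arithmetic progression}, arXiv:1104.2542.

\bibitem{FGHM} J. Friedlander, A. Granville, A. Hildebrand and H. Maier, \emph{Oscillation theorems for primes in arithmetic progressions and for sifting functions}, J. Amer. Math. Soc. \textbf{4} (1991), 25--86.

\bibitem{Fu} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{Gr} A. Granville, \emph{$ABC$ allows us to count squarefrees}, Internat. Math. Res. Notices (1998), no. 19, 991--1009.

\bibitem{GSh} A. Granville and X. Shao, \emph{Bombieri--Vinogradov for multiplicative functions, and beyond the $x^{1/2}$-barrier}, Adv. Math. \textbf{350} (2019), 304--358.

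\bibitem{GSo} A. Granville and K. Soundararajan, \emph{An uncertainty principle for arithmetic sequences}, Ann. of Math. \textbf{165} (2007), 593--635.

\bibitem{GR} B. Green and I. Z. Ruzsa, \emph{On the arithmetic Kakeya conjecture of Katz and Tao}, Period. Math. Hungar. \textbf{78} (2019), 135--151; arXiv:1712.02108.

\bibitem{Ho1} C. Hooley, \emph{On the power free values of polynomials}, Mathematika \textbf{14} (1967), 21--26.

\bibitem{Ho2} C. Hooley, \emph{A note on square-free numbers in arithmetic progressions}, Bull. London Math. Soc. \textbf{7} (1975), 133--138.

\bibitem{Ka} D. M. Kane, \emph{On the number of $ABC$ solutions with restricted radical sizes}, J. Number Theory \textbf{154} (2015), 32--43.

\bibitem{KT} N. H. Katz and T. Tao, \emph{New bounds for Kakeya problems}, J. Anal. Math. \textbf{87} (2002), 231--263.

\bibitem{Ma} B. Mazur, \emph{Questions about powers of numbers}, Notices Amer. Math. Soc. \textbf{47} (2000), 195--202.

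\bibitem{Mo} Y. Motohashi, \emph{An induction principle for the generalization of Bombieri's prime number theorem}, Proc. Japan Acad. \textbf{52} (1976), 273--275.

\bibitem{OA1} OpenAI, \emph{Squarefree values of quartics and power-free values of polynomials}, preprint (2026), github.com/openai/math.

\bibitem{OA2} OpenAI, \emph{Every four-dimensional Kakeya set has full Hausdorff dimension}, preprint (2026), github.com/openai/math.

\bibitem{Pan} M. Pandey, \emph{Squarefree numbers in short intervals: explicit and formalized}, arXiv:2608.06682.

\bibitem{Pas} H. Pasten, \emph{Arithmetic derivatives through geometry of numbers}, Canad. Math. Bull. \textbf{65} (2022), 906--923.

\bibitem{Po} D. H. J. Polymath, \emph{Variants of the Selberg sieve, and bounded intervals containing many primes}, Res. Math. Sci. \textbf{1} (2014), Art. 12; arXiv:1407.4897.

\bibitem{Ta} T. Tao, \emph{The Elliott--Halberstam conjecture implies the Vinogradov least quadratic nonresidue conjecture}, Algebra Number Theory \textbf{9} (2015), 1005--1034.

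\bibitem{WZ} H. Wang and J. Zahl, \emph{Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions}, arXiv:2502.17655.

\bibitem{Zh} L. Zhao, \emph{Large sieve inequality with characters to square moduli}, Acta Arith. \textbf{112} (2004), 297--308.

\end{thebibliography}

\end{document}
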